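\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{f_{\mathrm{KPZ}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}

\title[Additive functionals of asymmetric exclusion]{Scaling limits of additive functionals of the asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local Boltzmann-Gibbs principle on the KPZ scale for one-dimensional exclusion processes with a fixed non-zero drift, at density $1/2$. It implies the conjectured order $t^{4/3}$ for the variance of the occupation time, for all finite-range jump rates. For nearest-neighbor jumps we find the scaling limit of the additive functional of every local function: it is either a $2/3$-self-similar functional of the stationary KPZ fixed point, with explicit variance, or a Brownian motion. For nearest-neighbor jumps we also obtain the sharp rate of relaxation to equilibrium and a local limit theorem for the second class particle.
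\end{abstract}

\maketitle

\section{Introduction}

Let $\{\eta_t;t\ge0\}$ be a stationary exclusion process on $\bb Z$ and let $f$ be a local function of mean zero. Since the number of particles is conserved, correlations decay slowly, and the additive functional
\[
\int_0^t f(\eta_s)\,ds
\]
may fall outside the central limit theorem of Kipnis and Varadhan \cite{KV}. For symmetric jumps, the occupation time of the origin has variance of order $t^{3/2}$ \cite{Kip}. Gon\c calves and Jara \cite{GJ} gave a general treatment of this phenomenon. Their \emph{local Boltzmann-Gibbs principle} replaces $f$ by a multiple of the density in a box of size $\ell$, with a mean square error of order $t\ell+t^2/\ell^2$. Taking $\ell=\varepsilon\sqrt t$, they deduce the scaling limit of the additive functional from that of the density field. Their theorems cover reversible dynamics, mean-zero jumps, and drifts which vanish at least as fast as $t^{-1/4}$ on the time horizon $t$. The critical cases for reversible non-gradient dynamics were recently treated in \cite{GYZ}.

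A fixed non-zero drift is a different matter. At densities $\rho\neq1/2$, fluctuations travel away from the origin and additive functionals are diffusive \cite{Set1,SS}. At $\rho=1/2$ they do not travel, and the variance of the occupation time has been conjectured to be of order $t^{4/3}$; see \cite{BGS}, and \cite{Set3,GYZ} for recent accounts. The bounds in the literature are $t^{5/4}$ from below, in the sense of Laplace transforms \cite{Ber}, and $t^{3/2}$ from above \cite{LM}. The conjecture concerns the probability that a second class particle occupies one given site. The results on this particle in \cite{BS,BFP,Agg,LS} describe its law only on the scale $t^{2/3}$. The estimate of \cite{GJ} does not bridge the gap, because $t\ell$ is negligible compared with $t^{4/3}$ only when $\ell\ll t^{1/3}$.

In this article we replace the error $t\ell$ by $t\sqrt\ell$, up to a logarithmic factor which stays bounded when $\ell$ is of order $t^{2/3}$. The exponent $1/2$ is optimal. We prove the $t^{4/3}$ conjecture for all finite-range rates with a drift. For nearest-neighbor rates we obtain the constant in front of $t^{4/3}$ and a functional limit theorem for every local function. We also prove that the two-point function converges pointwise to the limit predicted by Pr\"ahofer and Spohn \cite{PS}. This convergence was known in the weak sense \cite{BFP,LS}.

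The spectral gap used in \cite{GJ} does not see the drift, so we estimate the semigroup $P_t$ instead. We show that $P_tf$ is of order $t^{-1/3}$, a rate left open in \cite{CCR}, and that $P_tf$ changes by much less when $f$ is translated by $o(t^{2/3})$ sites. Decay of the semigroup is also the route taken in \cite{GYZ}, by other methods. Our starting point is that two coupled stationary processes, whose densities differ by much more than $t^{-1/3}$, are locally ordered at time $t$, whatever their initial joint law. In last passage percolation, comparisons of this kind follow from the crossing of geodesics \cite{CP,BBS}. Here we place a rarefaction fan between the two processes and use Liggett's observation \cite{Lig} that the basic coupling creates no sign changes. The other main inputs are the concentration of the fan \cite{BO,ACG}, Martin's description of the two-type invariant measures \cite{Mar}, and the convergence to the KPZ fixed point \cite{ACH}. The passage from the Boltzmann-Gibbs principle to the scaling limit follows \cite{GJ}.

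Section \ref{s2} contains the notation and the results, and Section \ref{s3} collects the tools. The local Boltzmann-Gibbs principle is stated in Section \ref{s4} and proved there for nearest-neighbor jumps. The limit theorems are proved in Section \ref{s5}. Section \ref{s6} deals with finite-range jumps.

\section{Notation and results}\label{s2}

\subsection{Asymmetric exclusion processes}\label{s2.1}
Let $\Omega=\{0,1\}^{\bb Z}$. A function on $\Omega$ is \emph{local} if it depends on a finite set $\supp(f)$ of coordinates. We write $\tau_x\eta(z)=\eta(z+x)$ and $\tau_xf=f\circ\tau_x$. The configuration $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged, and $\nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta)$. For an interval $I$ of $\bb Z$ and for $\ell\in\bb N$, put
\[
N_I(\eta)=\sum_{x\in I}\eta(x),\qquad \eta^\ell=\frac1\ell\sum_{x=1}^\ell\eta(x).
\]

Let $p:\bb Z\setminus\{0\}\to[0,\infty)$ have a finite support which generates $\bb Z$, and a non-zero mean. After a reflection and a time change we may assume that $\sum_z zp(z)=1$. The exclusion process with rates $p$ has generator
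\[
Lf(\eta)=\sum_{x\ne y}p(y-x)\eta(x)(1-\eta(y))\nabla_{x,y}f(\eta)
\]
and semigroup $P_t$. We reserve the name \emph{ASEP} for the nearest-neighbor case $p(1)=1+q$, $p(-1)=q$, where $q\ge0$ is fixed. The case $q=0$ is the TASEP.

The Bernoulli product measure $\nu_\rho$ of density $\rho\in(0,1)$ is invariant. Unless stated otherwise, $\eta_0$ has law $\nu_\rho$. The norms $\|\cdot\|_1$, $\|\cdot\|_2$ and the inner product $\langle\cdot,\cdot\rangle$ refer to $\nu_\rho$. We put $\chi=\rho(1-\rho)$, $\varphi_f(\beta)=\int f\,d\nu_\beta$ and
\[
V_t(f)=\bb E\Big[\Big(\int_0^t\big(f(\eta_s)-\varphi_f(\rho)\big)ds\Big)^2\Big].
\]
The positive constants $c,C$ may change from line to line. They depend only on $p$, $\rho$ and the local function $f$ under consideration. We fix a time horizon $T>0$.

\subsection{The stationary KPZ fixed point}
Let $\{\fh(t,x);t\ge0,x\in\bb R\}$ be the KPZ fixed point \cite{MQR}, started from a two-sided Brownian motion with $\Var\fh(0,x)=2|x|$. It is a continuous field, and $\lambda^{-1/3}\fh(\lambda t,\lambda^{2/3}x)$ has the same law as $\fh$ for every $\lambda>0$. The KPZ scaling function is $\fk=g_{\mathrm{BR}}''/4$, where $g_{\mathrm{BR}}(w)$ is the variance of the Baik-Rains distribution with parameter $w$. It is a continuous probability density \cite{PS,BFP}. For $\varepsilon\in(0,1)$ define
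\[
\mc Z_t^\varepsilon=\frac1\varepsilon\int_0^t\big(\fh(s,\varepsilon)-\fh(s,0)\big)ds .
\]

\begin{theorem}\label{tZ}
As $\varepsilon\to0$, the process $\mc Z^\varepsilon$ converges in probability in $\mc C([0,T],\bb R)$ to a process $\mc Z$. This process has stationary increments, it is self-similar of index $2/3$, and
\[
\bb E[\mc Z_t^2]=9\fk(0)\,t^{4/3},\qquad \fk(0)>0.
\]
\end{theorem}

Thus $\mc Z_t$ gives a meaning to $\int_0^t\partial_x\fh(s,0)ds$, although $\fh(s,\cdot)$ is nowhere differentiable.

\subsection{Scaling limits}
In this subsection $\rho=1/2$. The scaling limit of the density of particles is known. For $x>0$ let
\[
Y^n_t(x)=\frac1{\sqrt n}\sum_{0<y\le 2nx}\big(2\eta_{2n^{3/2}t}(y)-1\big).
\]

\begin{proposition}[\cite{MQR,ACH}]\label{pKPZ}
For the ASEP, the finite-dimensional distributions of $(t,x)\mapsto Y^n_t(x)$ converge to those of $(t,x)\mapsto\fh(t,x)-\fh(t,0)$.
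\end{proposition}

Our main result is the counterpart, for a fixed drift, of Theorems 2.5 and 6.7 of \cite{GJ}.

\begin{theorem}\label{tmain}
Consider the ASEP at density $1/2$ and let $f$ be a local function. The process
\[
\Gamma^n_t(f)=\frac2n\int_0^{2n^{3/2}t}\big(f(\eta_s)-\varphi_f(1/2)\big)ds
\]
converges in distribution in $\mc C([0,T],\bb R)$ to $\varphi_f'(1/2)\mc Z$. Moreover,
\begin{equation}\label{evar}
\lim_{t\to\infty}t^{-4/3}V_t(f)=9\cdot2^{-10/3}\fk(0)\,\varphi_f'(1/2)^2 .
\end{equation}
\end{theorem}

The occupation time corresponds to $f(\eta)=\eta(0)$, for which $\varphi_f'=1$. When the limit above vanishes, the scaling is diffusive.

\begin{theorem}\label{tdeg}
Consider the ASEP at density $1/2$ and let $f$ be a local function with $\varphi_f(1/2)=\varphi_f'(1/2)=0$. Then $\sigma_f^2=\lim_{t\to\infty} V_t(f)/t$ exists in $[0,\infty)$, and $n^{-1/2}\int_0^{nt}f(\eta_s)ds$ converges in distribution in $\mc C([0,T],\bb R)$ to a Brownian motion of variance $\sigma_f^2$.
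\end{theorem}

The orders of the variances do not depend on the jumps being to nearest neighbors.

\begin{theorem}\label{tfr}
Let $p$ be any rates as in Section \ref{s2.1}, let $\rho=1/2$ and let $f$ be a local function. If $\varphi_f'(1/2)\neq0$, then $ct^{4/3}\le V_t(f)\le Ct^{4/3}$ for all large $t$. If $\varphi_f'(1/2)=0$, then $V_t(f)\le Ct$.
\end{theorem}

\subsection{Relaxation and the second class particle}
The next two theorems hold for the ASEP at every density $\rho\in(0,1)$.

\begin{theorem}\label{trelax}
For every local function $f$, every $t>0$ and every $u\ge0$,
\[
\nu_\rho\big(|P_tf-\varphi_f(\rho)|>ut^{-1/3}\big)\le Ce^{-cu^2}.
\]
In particular, $\|P_tf-\varphi_f(\rho)\|_2^2\le Ct^{-2/3}$.
\end{theorem}

Let $X_t$ be the position of a second class particle which starts at the origin, the other sites being distributed according to $\nu_\rho$. It is classical (see \cite{BS}) that
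\begin{equation}\label{eS}
\Cov(\eta_0(0),\eta_t(x))=\chi\,\bb P(X_t=x).
\end{equation}
Put $v=1-2\rho$ and $b_t=2\chi^{1/3}t^{2/3}$.

\begin{theorem}\label{tllt}
We have
\[
\lim_{t\to\infty}\ \sup_{x\in\bb Z}\Big|b_t\,\bb P(X_t=x)-\fk\Big(\frac{x-vt}{b_t}\Big)\Big|=0.
\]
\end{theorem}

The adjoint $P_t^*$ is conjugate to $P_t$ by the reflection of $\bb Z$. Hence all our estimates for $P_t$ also hold for $P_t^*$, and $\chi\bb P(X_{2t}=x)\le\|P_t\eta(0)-\rho\|_2^2$. Theorem \ref{tllt} therefore shows that the rate $t^{-2/3}$ in Theorem \ref{trelax} is attained.

\section{Auxiliary results}\label{s3}

Until the end of Section \ref{s5} the dynamics is the ASEP, except in the statement of Theorem \ref{tBG}. We put $\kappa=q/(1+q)\in[0,1)$ and $a_0=\min\{\rho,1-\rho\}/4$.

\subsection{The basic coupling}
Attach to each bond $\{x,x+1\}$ two Poisson clocks, of rates $1+q$ and $q$. The first clock sorts the pair $(\eta(x),\eta(x+1))$ in increasing order, and the second one in decreasing order. All the processes below use the same clocks, and their initial configurations are independent of the clocks. A \emph{discrepancy} between two configurations is a site where they differ. We use the following form of Liggett's observation \cite{Lig}.

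\begin{lemma}\label{lpi}
Let $H_0:\bb Z\to\bb Z$ satisfy $H_0(x)-H_0(x-1)=\eta_0'(x)-\eta_0(x)$. There is a nondecreasing map $\pi_t:\bb Z\to\bb Z$, which is a translation covariant function of $\eta_0$, $\eta_0'$ and the clocks, such that $H_t=H_0\circ\pi_t$ satisfies
\[
H_t(x)-H_t(x-1)=\eta_t'(x)-\eta_t(x).
\]
\end{lemma}

\begin{proof}
The bonds with no ring before time $t$ cut $\bb Z$ into finite intervals, so we can treat the rings one at a time, starting from the identity map. A ring at $\{x,x+1\}$ preserves the sum of $\eta'-\eta$ over these two sites, so only $H(x)$ has to be updated. If this sum is $\pm2$, nothing moves. Otherwise the two pairs are sorted in the same way after the ring, and their particle numbers differ by at most one. They then agree at $x$ or at $x+1$. If they agree at $x$, reset $\pi(x)$ to $\pi(x-1)$. If not, reset it to $\pi(x+1)$. In both cases $\pi$ remains nondecreasing.
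\end{proof}

Let $\zeta_t$ be the process started from the step $\zeta_0(x)=\mathbf 1\{x\le0\}$. If $\eta'_0=\zeta_0$ and $\eta_0$ is arbitrary, then $H_0$ is nondecreasing on $(-\infty,0]$ and nonincreasing on $[0,\infty)$. So $H_t$ has no decrease to the left of an increase:
\begin{equation}\label{ecross}
\text{there are no $x<y$ with }\zeta_t(x)<\eta_t(x)\text{ and }\zeta_t(y)>\eta_t(y).
\end{equation}

\subsection{Fluctuation estimates}
Let $h_t(x)=\sum_{y>x}\zeta_t(y)$. The next estimate comes from \cite{ACG}. We recall its derivation, in the form that we need.

\begin{proposition}\label{pstep}
For $\delta>0$ there are $c,C$ such that for $t\ge1$, $|x|\le(1-\delta)t$ and $0\le u\le t^{2/3}$,
\[
\bb P\Big(\Big|h_t(x)-\frac{(t-x)^2}{4t}\Big|\ge ut^{1/3}\Big)\le Ce^{-cu}.
\]
\end{proposition}

\begin{proof}
For $q=0$ this is the standard tail bound for exponential last passage times \cite{Joh,LR}. Let $q>0$. By particle-hole symmetry we may take $x\ge0$. Write $h=h_t(x)$ and $\Phi(k)=\prod_{i\ge0}(1+\kappa^{k+i})^{-1}$. Borodin and Olshanski \cite{BO} construct a random set $\mc X\subseteq\{0,1,\dots\}$, whose minimum $m$ is distributed as $h_t(x)$ for the TASEP, such that for all real $k$,
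\[
\bb E\,\Phi(h-k)=\bb E\prod_{z\in\mc X}(1+\kappa^{z-k})^{-1}.
\]
The product on the right lies between $\Phi(m-k)$ and $(1+\kappa^{m-k})^{-1}$. The function $\Phi$ is increasing, $0<\Phi(0)\le1/2$, and $1-\Phi(j)\le C\kappa^j$. Hence for $j\ge0$,
\[
\Phi(0)\bb P(h\ge k)\le\bb P(m>k-j)+\kappa^j,\qquad
\tfrac12\bb P(h\le k)\le\bb P(m<k+j)+C\kappa^j .
\]
Take $k=(t-x)^2/4t\pm ut^{1/3}$ and $j=ut^{1/3}/2$, and use the case $q=0$.
\end{proof}

Let $J_t$ be the net number of particles which cross the bond $\{0,1\}$ to the right up to time $t$.

\begin{proposition}\label{pX}
The stationary ASEP has the following properties.
\begin{itemize}
\item[i)] \cite{BS} For $t\ge1$, $\bb E|X_t-vt|\le Ct^{2/3}$. If $\rho=1/2$, also $\Var J_t\le Ct^{2/3}$.
\item[ii)] \cite{LS} For $t\ge1$, $\bb P(|X_t-vt|>t^{3/4})\le Ct^{-2}$.
\item[iii)] \cite{BFP}, \cite[Corollary 2.6]{LS} The law of $(X_t-vt)/b_t$ converges weakly to $\fk(w)dw$.
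\end{itemize}
\end{proposition}

Item ii) is a weak form of the exponential tail bound of \cite{LS}.

\subsection{Coupled invariant measures}
For $0<\alpha<\beta<1$ there is a unique law on ordered pairs of configurations which has marginals $\nu_\alpha,\nu_\beta$ and is invariant under translations and under the coupled dynamics \cite{Lig,FKS}. Martin \cite{Mar} describes it by a queue. Let $\omega_i$, $i\in\bb Z$, be independent, with value $1$ with probability $\alpha(1-\beta)$, value $-1$ with probability $\beta(1-\alpha)$, and value $0$ otherwise. Let $Q$ be the stationary Markov chain on $\{0,1,\dots\}$ with $Q_i=Q_{i-1}+\omega_i$, except that a step $\omega_i=-1$ is \emph{suppressed} with probability $\kappa^{Q_{i-1}}$, in which case $Q_i=Q_{i-1}$. Here $0^0=1$. Up to a reflection, the set of discrepancies has the law of the set of suppressed steps. By detailed balance and Euler's identity,
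\begin{equation}\label{eQ}
\bb P(Q_0=k)=(1-\theta)\theta^k\,\frac{\prod_{i\ge1}(1-\theta\kappa^i)}{\prod_{i=1}^k(1-\kappa^i)},\qquad\theta=\frac{\alpha(1-\beta)}{\beta(1-\alpha)}.
\end{equation}

For $0<a\le a_0$, let $\mu_a$ be a law on triples $\xi^-\le\eta\le\xi^+$ which has marginals $\nu_{\rho-a},\nu_\rho,\nu_{\rho+a}$ and is invariant under translations and under the coupled dynamics. Such a law is obtained as a limit point of time averages, starting from an ordered product coupling. Call an interval \emph{mixed} if it contains both a site where $\xi^-<\eta$ and a site where $\eta<\xi^+$.

\begin{lemma}\label{lmixed}
Under $\mu_a$, an interval of $r$ sites is mixed with probability at most $Ca^2r$.
\end{lemma}

\begin{proof}
We may assume $a^2r\le1$. For $\alpha<\beta$ in $[\rho-a,\rho+a]$, let $G(\alpha,\beta)$ be the probability that one of the steps $1,\dots,r$ is suppressed. By inclusion-exclusion and the uniqueness above, the probability to be estimated equals
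\[
G(\rho-a,\rho)+G(\rho,\rho+a)-G(\rho-a,\rho+a).
\]
It is therefore enough to show that $G(\alpha,\beta)=(\beta-\alpha)\gamma_r+O(a^2r)$, where $\gamma_r$ does not depend on $\alpha,\beta$.

Let $B(k,\omega)$ be the conditional probability of a suppression among these steps, given $Q_0=k$ and $\omega=(\omega_1,\dots,\omega_r)$. This function does not depend on $\alpha,\beta$. Let $m=\max_{j\le r}|\omega_1+\dots+\omega_j|$. Up to the first suppression $Q\ge k-m$, so $B(k,\omega)\le r\kappa^{k-m}$ for $k>m$. Since also $B\le1$,
\begin{equation}\label{eB}
\sum_{k\ge0}(k+1)^jB(k,\omega)\le C(m+\sqrt r)^{j+1},\qquad j=0,1.
\end{equation}
Write $E^{\alpha,\beta}$ for the expectation over $\omega$. The mean of $\omega_i$ is $\alpha-\beta=O(r^{-1/2})$, so Doob's inequality gives $E^{\alpha,\beta}m^2\le Cr$. This includes the case $\alpha=\beta=\rho$.

Since $1-\theta=(\beta-\alpha)/(\beta(1-\alpha))$, formula \eqref{eQ} gives
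\[
\big|\bb P(Q_0=k)-(\beta-\alpha)c_k\big|\le Ca^2(k+1),\qquad c_k=\chi^{-1}\prod_{i>k}(1-\kappa^i).
\]
Put $\Psi(\omega)=\sum_kc_kB(k,\omega)$. By \eqref{eB}, $\Psi\le C(m+\sqrt r)$ and
\[
G(\alpha,\beta)=(\beta-\alpha)E^{\alpha,\beta}\Psi+O(a^2r).
\]
The density of the law of $\omega$ under $E^{\alpha,\beta}$ with respect to its law under $E^{\rho,\rho}$ has variance at most $(1+Ca^2)^r-1\le Ca^2r$. By the Cauchy-Schwarz inequality, $|E^{\alpha,\beta}\Psi-E^{\rho,\rho}\Psi|\le Car$. The claim follows with $\gamma_r=E^{\rho,\rho}\Psi$.
\end{proof}

\subsection{Variance bounds and martingale approximation}
Let $\mc E_I(F)=\sum\|\nabla_{x,x+1}F\|_2^2$, the sum being over the bonds contained in $I$, and let $\mc E=\mc E_{\bb Z}$. For $F$ in the domain of $L$ we have $\langle F,-LF\rangle=\frac{1+2q}4\mc E(F)$. If $\supp(f)\subseteq\{1,\dots,\ell\}$, let $\psi_f(\ell)$ be the conditional expectation of $f$ given $\eta^\ell$. We use the following forms of the equivalence of ensembles, the Kipnis-Varadhan inequality and the spectral gap inequality.

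\begin{proposition}[see {\cite[Section 3]{GJ}}]\label{ptools}
Let $f,g$ be local functions of mean zero.
\begin{itemize}
\item[i)] If $\varphi_f'(\rho)=\varphi_f''(\rho)=0$, then $\|\psi_f(\ell)\|_2^2\le C\ell^{-3}$.
\item[ii)] If $|\langle g,F\rangle|\le K\mc E(F)^{1/2}$ for all local $F$, then $V_t(g)\le CK^2t$.
\item[iii)] If $\supp(g)$ is contained in an interval $I$ and $g$ has conditional mean zero given $N_I$, then $|\langle g,F\rangle|\le C|I|\,\|g\|_2\,\mc E_I(F)^{1/2}$ for all local $F$.
\end{itemize}
The constants in ii) and iii) do not depend on $g$.
\end{proposition}

The next statement is the theorem of Maxwell and Woodroofe \cite{MW}, in the functional form of Peligrad and Utev \cite{PU}, applied to the bounded, stationary, ergodic sequence $\int_{i-1}^if(\eta_s)ds$.

\begin{proposition}\label{pMW}
Let $f$ be a local function of mean zero with
\[
\sum_{n\ge1}n^{-3/2}\Big\|\int_0^nP_sf\,ds\Big\|_2<\infty .
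\]
Then $V_t(f)/t$ has a finite limit $\sigma_f^2$, and $n^{-1/2}\int_0^{nt}f(\eta_s)ds$ converges in distribution in $\mc C([0,T],\bb R)$ to a Brownian motion of variance $\sigma_f^2$.
\end{proposition}

\section{The local Boltzmann-Gibbs principle}\label{s4}

The following estimate should be compared with the bound $C(t\ell+t^2/\ell^2)$ of \cite[Theorem 4.3]{GJ}.

\begin{theorem}[Local Boltzmann-Gibbs principle]\label{tBG}
Let $p$ be any rates as in Section \ref{s2.1}, let $\rho=1/2$, and let $f$ be a local function with $\varphi_f(1/2)=0$. For all $t\ge0$ and $\ell\in\bb N$,
\begin{equation}\label{eBG}
\bb E\Big[\Big(\int_0^t\big\{f(\eta_s)-\varphi_f'(\tfrac12)(\eta_s^\ell-\tfrac12)\big\}ds\Big)^2\Big]\le Ct\sqrt\ell\,\log^4\big(e+\min\{\ell,t\ell^{-3/2}\}\big).
\end{equation}
\end{theorem}

In this section we prove it for the ASEP. There are four steps. The \emph{ordering estimate} compares two stationary processes of different densities. The \emph{relaxation estimate} is Theorem \ref{trelax}. The \emph{shift estimate} compares $P_tf$ with its translates, and it plays the role of the two-blocks estimate in \cite{GJ}. The last step treats functions with $\varphi_f'(1/2)=0$. In the first three steps $\rho\in(0,1)$ is arbitrary. A \emph{window} is a deterministic interval with at most $t^{2/3}$ sites.

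\subsection{Ordering and relaxation}

\begin{lemma}[Ordering estimate]\label{lorder}
Let $t\ge1$, let $\alpha<\beta$ belong to $[\rho-2a_0,\rho+2a_0]$ and put $M=(\beta-\alpha)t^{1/3}$. For every coupling $(\eta_0,\xi_0)$ of $\nu_\alpha$ and $\nu_\beta$ and every window $W$,
\[
\bb P\big(\eta_t(x)>\xi_t(x)\text{ for some }x\in W\big)\le Ce^{-cM^2}.
\]
\end{lemma}

\begin{proof}
We may assume $M\ge12$. Put $a=\beta-\alpha$ and $w=\lceil at/4\rceil$, so that $t^{2/3}\le w\le at/3$. The density profile of $\zeta_t$ is $\varrho(x)=(t-x)/2t$. Since $1/2t\le a/8$, there is an integer $y$ with $\varrho(y-w)\in[\beta-a/4,\beta-a/8]$. Since $3w/2t\le a/2$,
\[
\alpha+a/8\le\varrho\le\beta-a/8\quad\text{on }[y-w,y+2w].
\]
The coupling is arbitrary, so after a translation we may assume $W\subseteq(y,y+w]$. Let $I_-=(y-w,y]$ and $I_+=(y+w,y+2w]$.

We have $aw\ge M^2t^{1/3}/4$ and $a^2w\ge M^3/4$. By Proposition \ref{pstep} and Hoeffding's inequality, outside an event of probability $Ce^{-cM^2}$ the four numbers
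\[
N_{I_\pm}(\zeta_t)-\int_{I_\pm}\varrho(x)dx,\qquad N_{I_+}(\eta_t)-\alpha w,\qquad N_{I_-}(\xi_t)-\beta w
\]
are smaller than $aw/16$ in absolute value. In that case $N_{I_+}(\zeta_t)>N_{I_+}(\eta_t)$, so $\zeta_t>\eta_t$ at some site of $I_+$. By \eqref{ecross}, $\eta_t\le\zeta_t$ on $W$. Likewise $\zeta_t<\xi_t$ at some site of $I_-$, and \eqref{ecross} applied to $\xi$ gives $\zeta_t\le\xi_t$ on $W$.
\end{proof}

\begin{lemma}\label{lD}
Let $1\le M\le a_0t^{1/3}$ and $|\alpha-\rho|,|\beta-\rho|\le Mt^{-1/3}$. Let $(\eta_0,\eta_0')$ be any coupling of $\nu_\alpha$ and $\nu_\beta$, and let $D$ be the number of discrepancies between $\eta_t$ and $\eta_t'$ in a window $W$. Then $\bb E[D^2]\le CM^2t^{2/3}$.
\end{lemma}

\begin{proof}
Let $2M\le u\le2a_0t^{1/3}$ and run two more processes $\xi^\pm$, of densities $\rho\pm ut^{-1/3}$. By Lemma \ref{lorder}, outside an event of probability $Ce^{-cu^2}$ both $\eta_t$ and $\eta'_t$ lie between $\xi^-_t$ and $\xi_t^+$ on $W$. Then $D\le N_W(\xi^+_t)-N_W(\xi_t^-)$. The mean of this difference is at most $2ut^{1/3}$, so Hoeffding's inequality for each term gives
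\[
\bb P(D>4ut^{1/3})\le Ce^{-cu^2}.
\]
Since $D\le t^{2/3}$, this extends to all $u\ge2M$ after decreasing $c$. Now integrate in $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trelax}]
By linearity we may take $f=\prod_{x\in A}\eta(x)$ with $A$ finite and nonempty. Let $1\le M\le a_0t^{1/3}$ and $a=Mt^{-1/3}$. Let $\xi_0$ have law $\nu_{\rho+a}$ and be \emph{independent} of $\eta_0$. Take a window $W$ with $\lfloor t^{2/3}\rfloor$ sites, and let $D$ count the discrepancies between $\eta_t$ and $\xi_t$ in $W$. By translation invariance, the Cauchy-Schwarz inequality and the two lemmas above,
\begin{equation}\label{ewrong}
\bb P(\eta_t(0)>\xi_t(0))\le\frac1{|W|}\bb E\big[D\,\mathbf 1\{\eta_t\not\le\xi_t\text{ on }W\}\big]\le Ca\,e^{-cM^2}.
\end{equation}
Now take the conditional expectation given $\eta_0$ in the inequality
\[
f(\eta_t)\le f(\xi_t)+\sum_{x\in A}\mathbf 1\{\eta_t(x)>\xi_t(x)\}.
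\]
Since $\xi_t$ is independent of $\eta_0$, the first term on the right gives $\varphi_f(\rho+a)\le\varphi_f(\rho)+|A|a$. By \eqref{ewrong},
\[
\int\big(P_tf-\varphi_f(\rho)-|A|a\big)_+d\nu_\rho\le Ca\,e^{-cM^2}.
\]
Markov's inequality yields $\nu_\rho(P_tf-\varphi_f(\rho)>2|A|Mt^{-1/3})\le Ce^{-cM^2}$. The lower tail is bounded in the same way, with the density $\rho-a$. Since $|P_tf-\varphi_f(\rho)|\le1$, the remaining values of $u$ and $t$ are covered by changing $c$ and $C$.
\end{proof}

\subsection{Translations}

\begin{lemma}[Shift estimate]\label{lshift}
For every local function $f$, every $t>0$ and every $\ell\in\bb N$,
\[
\|P_t(\tau_\ell f-f)\|_2^2\le C\frac{\sqrt\ell}t\log^3\big(e+t\ell^{-3/2}\big).
\]
\end{lemma}

We couple $\eta_0$ with its translate. The height difference $H_t$ is then of order $\sqrt\ell$. We will see that a window splits into few intervals on which $H_t$ is monotone, apart from a few short ones. So the window contains about $\sqrt\ell$ discrepancies.

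\begin{proof}
Put $\varepsilon=\ell t^{-2/3}$ and $\Lambda=\log(e+\varepsilon^{-3/2})$. If $\varepsilon\ge1/2$, or if $t$ is bounded, the claim follows from Theorem \ref{trelax}. So let $\varepsilon<1/2$ and let $t$ be large. Put
\[
M=C_0\Lambda^{1/2},\qquad a=Mt^{-1/3},\qquad k=\lceil2M\sqrt\ell\,\rceil.
\]
The constants $c$ below do not depend on $C_0$, and we fix $C_0\ge1$ so large that each factor $e^{-cM^2}$ is at most $\varepsilon$. Since $\Lambda\le\log(e+t)$, we have $a\le a_0$ for large $t$. Let $W=\{1,\dots,2^m\ell\}$, where $t^{2/3}/2<2^m\ell\le t^{2/3}$. Then $m\le C\Lambda$.

Sample $(\xi_0^-,\eta_0,\xi_0^+)$ from $\mu_a$ and put $\eta_0'=\tau_\ell\eta_0$. Let $D$ be the number of discrepancies between $\eta_t$ and $\eta'_t$ in $W$. We apply Lemma \ref{lpi} with the stationary sequence
\[
H_0(x)=N_{(x,x+\ell]}(\eta_0)-\lfloor\rho\ell\rfloor .
\]

\emph{Step 1: the height difference.} Let $U_0(x)$ be the value of $H_0$ at the last site $y\le x$ with $H_0(y)\in k\bb Z$. Such a site exists almost surely. The sequence $U_0$ is stationary, its jumps have size $k$, and $|H_0-U_0|<k$. Let $R$ be the number of $x\in\{1,\dots,\ell\}$ with $U_0(x)\ne U_0(x-1)$.

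On $\{0,\dots,\ell\}$, $H_0-H_0(0)$ is a symmetric random walk with independent steps of variance at most $1/2$. Let $s_0=0$, and let $s_{j+1}$ be the first time after $s_j$ at which this walk is at distance at least $k/2$ from its position at $s_j$. Since $k^2\ge4\ell$, Kolmogorov's inequality gives $\bb P(s_j\le\ell)\le2^{-j}$. If $x<x'$ are consecutive jumps of $U_0$ in $\{1,\dots,\ell\}$, then $|H_0(x')-H_0(x)|=k$, so $(x,x']$ contains some $s_j$. Hence $\bb E[R^2]\le C$.

A jump of $U_0$ in $\{1,\dots,\ell\}$ to a non-zero value requires $\max_{0\le x\le\ell}|H_0(x)|\ge k$. By Hoeffding's maximal inequality, this has probability at most $Ce^{-cM^2}$. By the Cauchy-Schwarz inequality, such jumps have density at most $C\ell^{-1}e^{-cM^2}$. Of any two consecutive jumps, at least one leads to a non-zero value. Therefore
\[
\bb E|U_0(0)-U_0(-1)|\le Ck\ell^{-1}e^{-cM^2}\le Ckt^{-2/3}.
\]
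Put $U_t=U_0\circ\pi_t$, so that $|H_t-U_t|<k$. By translation invariance,
\begin{align*}
\bb E|U_t(1)-U_t(0)|&\le\sum_{y}\bb E\big[|U_0(y)-U_0(y-1)|\,\mathbf 1\{\pi_t(0)<y\le\pi_t(1)\}\big]\\
&=\bb E\Big[|U_0(0)-U_0(-1)|\sum_y\mathbf 1\{\pi_t(-y)<0\le\pi_t(1-y)\}\Big].
\end{align*}
The last sum is at most $1$, because $\pi_t$ is nondecreasing. Thus
\begin{equation}\label{eU}
\bb E\sum_{x\in W}|U_t(x)-U_t(x-1)|\le Ck .
\end{equation}

\emph{Step 2: the number of discrepancies.} Let $\mc G$ be the event that $\xi_t^-\le\eta_t'\le\xi_t^+$ on $W$. By Lemmas \ref{lorder} and \ref{lD},
\begin{equation}\label{ebad}
\bb E[D\mathbf 1_{\mc G^c}]\le Ct^{1/3}e^{-cM^2}\le C\sqrt\ell .
\end{equation}
The triple $(\xi^-_t,\eta_t,\xi_t^+)$ has law $\mu_a$, and ``mixed'' now refers to this triple. Starting from $W$, bisect every mixed interval with more than $\ell$ sites. We end with a partition of $W$ into $\mc N$ intervals. Each of them is either not mixed, or is one of the $2^m$ blocks $(j\ell,(j+1)\ell]$. By Lemma \ref{lmixed}, the expected number of bisections at each of the $m$ levels is at most $Ca^2|W|\le CM^2$. Hence $\bb E\mc N\le C\Lambda^2$.

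Suppose that $\mc G$ occurs. In $W$, the function $H_t$ increases only at sites where $\eta_t<\xi^+_t$, and it decreases only at sites where $\xi^-_t<\eta_t$. So if $I=(x,y]\subseteq W$ is not mixed, $H_t$ is monotone on $[x,y]$. The number of discrepancies in $I$ is then
\[
|H_t(y)-H_t(x)|\le2k+\sum_{z\in I}|U_t(z)-U_t(z-1)| .
\]
In a block $I$, the number of discrepancies is at most $K_I=N_I(\xi_t^+)-N_I(\xi_t^-)$. Therefore
\[
D\mathbf 1_{\mc G}\le2k\mc N+\sum_{x\in W}|U_t(x)-U_t(x-1)|+\sum_{\text{blocks }I}(K_I-2k)_+ .
\]
We have $\bb EK_I=2a\ell\le k$, so Hoeffding's inequality gives $\bb E(K_I-2k)_+\le C\sqrt\ell\,e^{-cM^2}$. There are at most $1/\varepsilon$ blocks. Together with \eqref{eU} and \eqref{ebad}, this gives
\[
\bb ED\le Ck\Lambda^2\le C\sqrt\ell\,\Lambda^{5/2}.
\]

\emph{Step 3: from $L^1$ to $L^2$.} Let $F=P_t(\tau_\ell f-f)$. Then $F(\eta_0)=\bb E[f(\eta_t')-f(\eta_t)\,|\,\eta_0]$, and by translation invariance
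\[
\|F\|_1\le C\,\bb P(\eta_t(0)\ne\eta_t'(0))=C\,\frac{\bb ED}{|W|}\le C\sqrt\ell\,t^{-2/3}\Lambda^{5/2}.
\]
By Theorem \ref{trelax}, $\nu_\rho(|F|>ut^{-1/3})\le Ce^{-cu^2}$, uniformly in $\ell$. Splitting according to whether $|F|\le Mt^{-1/3}$, we get
\[
\|F\|_2^2\le Mt^{-1/3}\|F\|_1+Ct^{-2/3}e^{-cM^2}\le C\sqrt\ell\,t^{-1}\Lambda^3 .\qedhere
\]
\end{proof}

\subsection{Functions orthogonal to the density}
For the rest of this section $\rho=1/2$. For fixed $\ell$, the bound of Lemma \ref{lshift} just fails to be integrable in $t$. The Dirichlet form gives the missing power.

\begin{lemma}\label{lgrad}
For every local function $f$ and every $t>0$, $\|P_t(\tau_1f-f)\|_2\le Ct^{-11/20}$.
\end{lemma}

\begin{proof}
We may assume that $t$ is large. Put $g=\tau_1f-f$. We have $\frac d{ds}\|P_sg\|_2^2=-\frac{1+2q}2\mc E(P_sg)$. By Lemma \ref{lshift}, there is $s\in[t/2,t]$ such that $F=P_sg$ satisfies
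\[
\mc E(F)\le Ct^{-1}\|P_{t/2}g\|_2^2\le Ct^{-2}\log^3t .
\]
Let $n=\lceil2t^{3/4}\rceil$ and let $\tilde F$ be the conditional expectation of $F$ given the coordinates in $[-n,n]$. Changing the coordinate $\eta(x)$ creates a second class particle at $x$. It changes $F$ by at most $2\|g\|_\infty$ times the probability that this particle is in $\supp(g)$ at time $s$. By the Efron-Stein inequality and Proposition \ref{pX} ii),
\[
\|F-\tilde F\|_2^2\le C\sum_{|x|>n}\bb P\big(x+X_s\in\supp(g)\big)\le C\,\bb P(|X_s|>t^{3/4})\le Ct^{-2}.
\]
Let $\sigma:\Omega\to\Omega$ perform the exchanges across $\{-n,-n+1\},\dots,\{n,n+1\}$, in this order. Then $\tilde F\circ\sigma=\tau_1\tilde F$. Each exchange preserves $\nu_\rho$, so
\[
\|F\circ\sigma-F\|_2\le\sum_{|x|\le n}\|\nabla_{x,x+1}F\|_2\le\big((2n+1)\mc E(F)\big)^{1/2}.
\]
Since $P_{t-s}$ is a contraction which commutes with $\tau_1$,
\[
\|P_t(\tau_1g-g)\|_2\le\|\tau_1F-F\|_2\le\|F\circ\sigma-F\|_2+2\|F-\tilde F\|_2\le Ct^{-5/8}\log^{3/2}t .
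\]
For every $\ell$ we have $\ell g=(\tau_\ell f-f)-\sum_{j=0}^{\ell-1}(\tau_jg-g)$. Using Lemma \ref{lshift} again,
\[
\|P_tg\|_2\le C\big(\ell^{-3/4}t^{-1/2}+\ell t^{-5/8}\big)\log^{3/2}t .
\]
With $\ell=\lceil t^{1/14}\rceil$ this is at most $Ct^{-31/56}\log^{3/2}t$, and $31/56>11/20$.
\end{proof}

\begin{lemma}\label{ldeg}
Let $f$ be local with $\varphi_f(1/2)=\varphi_f'(1/2)=0$. Then $\|\int_0^tP_sf\,ds\|_2\le Ct^{49/100}$ for $t\ge1$. Consequently $V_t(f)\le Ct$ for all $t\ge0$.
\end{lemma}

\begin{proof}
The second claim follows from the first one by Proposition \ref{pMW}. For the first, consider the centered current
\[
j=(1+q)\eta(0)(1-\eta(1))-q\,\eta(1)(1-\eta(0))-\tfrac14 .
\]
We have $\int_0^tP_sj(\eta_0)ds=\bb E[J_t-t/4\,|\,\eta_0]$, whose norm is at most $Ct^{1/3}$ by Proposition \ref{pX} i). Also $\varphi_j(\beta)=-(\beta-1/2)^2$. After adding a multiple of $j$ to $f$ and translating, we may therefore assume that $\varphi_f''(1/2)=0$ and $\supp(f)\subseteq\{1,\dots,\ell_0\}$.

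We use the dyadic decomposition of \cite{GJ}. Put $\ell_i=2^i\ell_0$, $g_0=f-\psi_f(\ell_0)$ and $g_i=\psi_f(\ell_{i-1})-\psi_f(\ell_i)$ for $i\ge1$. By Proposition \ref{ptools} i), $f=\sum_ig_i$ in $L^2$ and $\|g_i\|_2\le C\ell_i^{-3/2}$. Moreover $g_i$ has conditional mean zero given $\eta^{\ell_i}$. Let $A_\ell=\ell^{-1}\sum_{x=0}^{\ell-1}\tau_x$. A bond belongs to at most $\min\{\ell,\ell_i\}$ of the intervals $(x,x+\ell_i]$ with $0\le x<\ell$. By Proposition \ref{ptools} iii) and the Cauchy-Schwarz inequality,
\[
|\langle A_\ell g_i,F\rangle|\le C\ell_i^{-1/2}\Big(\frac{\min\{\ell,\ell_i\}}{\ell}\,\mc E(F)\Big)^{1/2}=C\max\{\ell,\ell_i\}^{-1/2}\mc E(F)^{1/2}.
\]
The sum over $i$ is at most $C\ell^{-1/4}\mc E(F)^{1/2}$. By Jensen's inequality and Proposition \ref{ptools} ii),
\[
\Big\|\int_0^tP_sA_\ell f\,ds\Big\|_2\le V_t(A_\ell f)^{1/2}\le Ct^{1/2}\ell^{-1/4}.
\]
By Lemma \ref{lgrad}, $\int_0^t\|P_s(f-A_\ell f)\|_2\,ds\le C\ell t^{9/20}$. Take $\ell=\lceil t^{1/25}\rceil$.
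\end{proof}

\begin{proof}[Proof of Theorem \ref{tBG} for the ASEP]
Lemma \ref{ldeg} applies to $f-\varphi_f'(1/2)(\eta(0)-1/2)$. So it remains to bound $V_t(g)$ for $g=\eta(0)-\eta^\ell$, which is the average of $\eta(0)-\eta(x)$ over $1\le x\le\ell$. For such $x$,
\[
\sqrt x\log^3(e+sx^{-3/2})\le C\sqrt\ell\log^3(e+s\ell^{-3/2}).
\]
Write $\langle g,P_sg\rangle=\langle P^*_{s/2}g,P_{s/2}g\rangle$. Theorem \ref{trelax} and Lemmas \ref{lshift} and \ref{lgrad} give
\[
|\langle g,P_sg\rangle|\le C\min\Big\{s^{-2/3},\ \frac{\sqrt\ell}s\log^3(e+s\ell^{-3/2}),\ \ell^2s^{-11/10}\Big\},
\]
with $C$ independent of $\ell$. We insert this in $V_t(g)\le2t\int_0^t|\langle g,P_sg\rangle|ds$. We use the first bound for $s\le\ell^{3/2}$ and the third one for $s\ge\ell^{15}$. Each contributes at most $C\sqrt\ell$ to the integral. On the remaining range, the second bound contributes at most $C\sqrt\ell\log^4(e+\min\{t,\ell^{15}\}\ell^{-3/2})$. This proves \eqref{eBG}.
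\end{proof}

\section{Proofs of the limit theorems}\label{s5}

Theorem \ref{tdeg} follows from Lemma \ref{ldeg} and Proposition \ref{pMW}. We turn to the other results.

\subsection{The second class particle and the proof of Theorem \ref{tllt}}
Let $g=\eta(0)-\rho$. By \eqref{eS}, $\chi\bb P(X_t=x)=\langle P^*_{t/2}g,\tau_xP_{t/2}g\rangle$. By Theorem \ref{trelax} and Lemma \ref{lshift}, for $1\le\ell\le b_t$,
\begin{equation}\label{eholder}
\begin{split}
b_t\big|\bb P(X_t=x+\ell)-\bb P(X_t=x)\big|&\le Ct^{2/3}\|P^*_{t/2}g\|_2\,\|P_{t/2}(\tau_\ell g-g)\|_2\\
&\le C(\ell/b_t)^{1/5}.
\end{split}
\end{equation}
Fix $\delta\in(0,1)$, and put $\ell=\lfloor\delta b_t\rfloor$ and $w=(x-vt)/b_t$. By \eqref{eholder}, $b_t\bb P(X_t=x)$ is within $C\delta^{1/5}$ of $(b_t/\ell)\bb P(x<X_t\le x+\ell)$. The limit law in Proposition \ref{pX} iii) has no atoms, so the distribution functions converge uniformly. Hence, uniformly in $x$,
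\[
\frac{b_t}\ell\,\bb P(x<X_t\le x+\ell)-\frac1\delta\int_w^{w+\delta}\fk(u)\,du\longrightarrow0 .
\]
By \eqref{eholder}, these averages of $\fk$ are H\"older continuous in $w$, uniformly in $\delta$. So $\fk$ is uniformly continuous. Letting $\delta\to0$ proves the theorem. \qed

\subsection{The variance}\label{s5.2}
From now on $\rho=1/2$, so that $v=0$ and $b_t=2^{1/3}t^{2/3}$. By \eqref{eS},
\[
V_t(\eta(0))=\frac12\int_0^t(t-s)\,\bb P(X_s=0)\,ds .
\]
Since $\int_0^t(t-s)s^{-2/3}ds=\frac94t^{4/3}$, Theorem \ref{tllt} gives \eqref{evar} for $f=\eta(0)$. Lemma \ref{ldeg} extends it to all local $f$. Together with the trivial bound $V_t(f)\le Ct^2$, this shows that
\begin{equation}\label{emom}
V_t(f)\le Ct^{4/3}\qquad\text{for all }t\ge0 .
\end{equation}
By Minkowski's inequality, translation invariance and \eqref{eS},
\begin{equation}\label{ejensen}
V_t(\eta(0))\ge V_t(\eta^\ell)=\frac1{2\ell}\int_0^t(t-s)\,\bb E\big(1-|X_s|/\ell\big)_+ds .
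\end{equation}
For $t\ge1$, Proposition \ref{pX} i) allows us to choose $\ell\le Ct^{2/3}$ with $\bb E|X_s|\le\ell/2$ for all $s\le t$. Then the right-hand side is at least $t^2/8\ell\ge ct^{4/3}$. Hence $\fk(0)>0$.

\begin{remark}
We have $V_t(\eta^\ell)\le t^2/4\ell$. If $\varphi_f'(1/2)\ne0$ and $\ell=\lceil At^{2/3}\rceil$ with $A$ large and fixed, both sides of \eqref{eBG} are therefore of order $t^{4/3}$. So the power $\sqrt\ell$ cannot be lowered. We expect that the logarithm in \eqref{eBG} can be removed, but we do not prove this.
\end{remark}

\subsection{Proof of Theorems \ref{tZ} and \ref{tmain}}
For $\varepsilon\in(0,1)$ and $n$ large, put $\ell=\lfloor2n\varepsilon\rfloor$ and
\[
\mc Z^{n,\varepsilon}_t=\Gamma^n_t(\eta^\ell)=\frac{2n}\ell\int_0^tY^n_s(\varepsilon)\,ds .
\]
For each $s$, $Y^n_s(\varepsilon)$ is a normalized sum of independent signs, so its $L^r$ norm is at most $C\sqrt r$ for all $r\ge1$. By Proposition \ref{pKPZ}, uniform integrability and dominated convergence, all joint moments of the variables $\mc Z_t^{n,\varepsilon}$, for finitely many pairs $(t,\varepsilon)$, converge to those of the $\mc Z^\varepsilon_t$. The limits have Gaussian tails, so their joint law is determined by these moments. Hence the joint laws converge as well.

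Theorem \ref{tBG} at time $2n^{3/2}t$ gives
\begin{equation}\label{eenergy}
\limsup_{n\to\infty}\bb E\big[\big(\Gamma^n_t(f)-\varphi_f'(1/2)\mc Z_t^{n,\varepsilon}\big)^2\big]\le Ct\sqrt\varepsilon\,\log^4\big(e+t\varepsilon^{-3/2}\big),
\end{equation}
and the right-hand side vanishes as $\varepsilon\to0$. Apply this with $f=\eta(0)$ and two values of $\varepsilon$. It follows that $\mc Z_t^\varepsilon$ is Cauchy in $L^2$ as $\varepsilon\to0$. Call the limit $\mc Z_t$. By \eqref{eenergy} again, the finite-dimensional distributions and the second moments of $\Gamma^n(f)$ converge to those of $\varphi_f'(1/2)\mc Z$. In particular, by \eqref{evar},
\[
\bb E[\mc Z_t^2]=\lim_{n\to\infty}4n^{-2}V_{2n^{3/2}t}(\eta(0))=9\fk(0)t^{4/3}.
\]

The processes $\Gamma^n(f)$ and $\mc Z^{n,\varepsilon}$ have stationary increments, and hence so do $\mc Z^\varepsilon$ and $\mc Z$. By \eqref{emom} and \eqref{ejensen},
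\[
\bb E\big[(\Gamma^n_t(f)-\Gamma^n_s(f))^2\big]+\bb E\big[(\mc Z_t^\varepsilon-\mc Z_s^\varepsilon)^2\big]\le C|t-s|^{4/3},
\]
uniformly in $n$ and $\varepsilon$. Since $4/3>1$, Kolmogorov's criterion shows that both families are tight in $\mc C([0,T],\bb R)$, and that $\mc Z$ has a continuous version. This proves Theorem \ref{tmain}. Tightness and $L^2$ convergence at each time give $\mc Z^\varepsilon\to\mc Z$ in probability, uniformly on $[0,T]$. Finally, by the scale invariance of $\fh$, the processes $t\mapsto\mc Z_{\lambda t}^{\lambda^{2/3}\varepsilon}$ and $t\mapsto\lambda^{2/3}\mc Z_t^\varepsilon$ have the same law. Letting $\varepsilon\to0$ gives the self-similarity of $\mc Z$. \qed

\section{Additive functionals of finite-range exclusion processes}\label{s6}

Let $p$ be any rates as in Section \ref{s2.1}, and let $\rho=1/2$. Discrepancies can now jump over each other, so Lemma \ref{lpi} is not available. We transfer the variance bounds from the TASEP instead. For a local function $g$ of mean zero and $\lambda>0$, put
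\begin{equation}\label{eR}
R_\lambda(g)=\langle g,(\lambda-L)^{-1}g\rangle=\frac{\lambda^2}2\int_0^\infty e^{-\lambda s}V_s(g)\,ds .
\end{equation}
We write $R^0_\lambda$ and $V^0_t$ for the corresponding quantities for the TASEP. The following comparison is due to Sethuraman. It was applied to the diffusivity in the same way by Quastel and Valk\'o \cite{QV}.

\begin{proposition}[\cite{Set2}]\label{pSet}
There are constants $C,c_1,c_2>0$ such that for all local $g$ of mean zero and all $\lambda>0$,
\[
C^{-1}R^0_{c_1\lambda}(g)\le R_\lambda(g)\le CR^0_{c_2\lambda}(g).
\]
\end{proposition}

\begin{proof}[Proof of Theorems \ref{tBG} and \ref{tfr}]
Let $\lambda=1/t$ and $u=(\lambda-L)^{-1}g$. Then $R_\lambda(g)=\lambda\|u\|_2^2+\langle u,-Lu\rangle$, and
\[
\int_0^tg(\eta_s)ds=\mc M_t+u(\eta_0)-u(\eta_t)+\lambda\int_0^tu(\eta_s)ds,
\]
where $\mc M$ is a martingale with $\bb E[\mc M_t^2]=2t\langle u,-Lu\rangle$. Hence $V_t(g)\le15\,tR_{1/t}(g)$. By Proposition \ref{pSet} and \eqref{eR},
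\[
V_t(g)\le C\int_0^\infty e^{-c_2r}\,V^0_{rt}(g)\,dr ,
\]
with $C$ independent of $g$. When $t$ is replaced by $rt$, the right-hand sides of \eqref{eBG} and \eqref{emom} are multiplied by at most $C(1+r)^2$. So both bounds pass from the TASEP to the rates $p$. This proves Theorem \ref{tBG}. Its case $\ell=1$ reads
\begin{equation}\label{eone}
V_t\big(f-\varphi_f'(1/2)\eta(1)\big)\le Ct,
\end{equation}
so both upper bounds of Theorem \ref{tfr} are proved.

By \eqref{eone}, it is enough to prove the lower bound for $g=\eta(0)-1/2$. By \eqref{evar} for the TASEP and Proposition \ref{pSet}, $R_\lambda(g)\ge c\lambda^{-1/3}$ for small $\lambda$. Identity \eqref{eS} holds for all $p$, so $\langle g,P_sg\rangle\ge0$ and $V_s(g)$ is nondecreasing in $s$. Splitting the integral in \eqref{eR} at $s=t$ and using the upper bound for $s\ge t$, we obtain
\[
c\lambda^{-1/3}\le\frac\lambda2V_t(g)+C\lambda^{-1/3}\int_{\lambda t}^\infty e^{-r}r^{4/3}dr .
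\]
Take $\lambda=A/t$, with $A$ so large that the last term is at most half of the left-hand side. This gives $V_t(g)\ge ct^{4/3}$ for large $t$.
\end{proof}

\begin{remark}
For general $p$, Theorem \ref{tfr} shows that $\Gamma^n(f)$ is tight. We do not identify its limit. The only missing input is Proposition \ref{pKPZ} for these rates: given that convergence, Theorem \ref{tBG} and the argument following \eqref{eenergy} yield Theorem \ref{tmain} for $p$.
\end{remark}

\end{document}
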